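\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,a4wide,enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{problem}[equation]{Problem}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gg}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\ZZ}{\mathcal Z}
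\newcommand{\uu}{\mathfrak u}
\newcommand{\Cc}{\mathfrak C_c}
\newcommand{\Mz}{\mathfrak M_0}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ess}{\mathrm{ess}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\rg}{\mathbf r}
\newcommand{\sr}{\mathbf s}
\newcommand{\Hum}{\textup{(Hum)}}
\newcommand{\Wit}{\textup{(Wit)}}
\newcommand{\Evr}{\textup{(Evr)}}
\newcommand{\Cyc}{\textup{(Cyc)}}
\newcommand{\Min}{\textup{(Min)}}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}
\title[Singular ideals of arbitrary \'etale groupoids]{Singular ideals of arbitrary \'etale groupoids\\ and simplicity for self-similar actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the singular ideal in the reduced $C^*$-algebra of an \'etale groupoid is zero, without any finiteness, countability or amenability assumption. The criterion asks for an amenable subgroup of each isotropy group on which an explicit system of linear equations has no nonzero finitely supported solution. It also forces the singular ideals of all reduced $L^P$-operator algebras to vanish.

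If the isotropy groups are amenable, then each of these ideals is zero exactly when it contains no nonzero quasi-continuous compactly supported function. Hence the $L^P$-operator algebra of any self-similar action with amenable groupoid is simple if and only if the complex Steinberg algebra is simple. Amenability cannot be dropped: we give a self-similar action of a free group whose Steinberg algebra is simple over every field and whose reduced $C^*$-algebra is not simple.
\end{abstract}

\maketitle

\section*{Introduction}

The groupoids that model the algebras of self-similar groups \cite{Nek} are often not Hausdorff. The reduced $C^*$-algebra of such a groupoid may contain nonzero functions that vanish on a dense set. These form the \emph{singular ideal}, which Clark, Exel, Pardo, Sims and Starling \cite{CEPSS} identified as an obstruction to simplicity. Two questions go back to their work. Which groupoids have zero singular ideal? And is it enough to test compactly supported functions, so that $C^*$-simplicity can be read off from the Steinberg algebra?

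Brix, Gonzales, Hume and Li \cite{BGHL} answered both questions for \emph{finitely non-Hausdorff} groupoids, in which each point is inseparable from only finitely many others. Kwa\'sniewski and Mundey \cite{KM} extended that theorem to reduced groupoid Banach algebras. They deduced ideal detection and simplicity criteria for $L^P$-operator algebras of self-similar actions, under the same finiteness assumption. This paper removes the assumption. It contains:
\begin{enumerate}[label=(\alph*)]
\item an algebraic criterion for the vanishing of the singular ideal of \emph{any} \'etale groupoid;
\item a positive answer to the second question for all groupoids with \emph{amenable isotropy}, and for all $L^P$-operator algebras;
\item a negative answer to the second question in general.
\end{enumerate}

Ad (a). Groupoids with torsion-free isotropy were treated by Neshveyev and Schwartz \cite{NS}. Hume \cite{Hume1} gave a general analytic criterion, in terms of a local form of weak containment of quasi-regular representations. His recent preprint \cite{Hume2} states an algebraic criterion under an amenability hypothesis, in terms of cosets of \emph{finite} subgroups. Example~\ref{ex:hyperplanes} shows that the condition in \cite[Corollary B and Theorem G]{Hume2}, as formulated in the version of 3 December 2026, is not necessary. We use no result of that preprint.

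Ad (b). For $C^*$-algebras a positive answer was known when the isotropy groups are direct limits of virtually torsion-free solvable groups, and in some further cases \cite[Theorems H and I]{Hume1}; see also \cite{GH}. For $L^P$-operator algebras it was known in the finitely non-Hausdorff case \cite{KM}.

Ad (c). Mart\'inez and Szak\'acs \cite{MaS} showed that compactly supported singular functions need not be dense in the singular ideal. Their examples do contain nonzero functions of this kind, and the second question is recorded as open in \cite{AS}.

\subsection*{Singular ideals}
Let $\Gg$ be an \'etale groupoid with locally compact Hausdorff unit space $X$. We follow the notation of \cite{KM}, recalled in Section~\ref{sec:groupoid}. Thus $\Cc(\Gg)$ is the convolution algebra, $\Mz(\Gg)$ is the space of singular functions in its uniform closure, and $J^P_{\sing}(\Gg,\sigma)$ is the singular ideal of $F^P_{\red}(\Gg,\sigma)$. Here $\varnothing\ne P\subseteq[1,\infty]$ and $\sigma$ is a continuous $2$-cocycle.

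Each $x\in X$ determines a closed conjugation invariant family $\XX(x)$ of subgroups of the isotropy group $\Gg_x^x$. Its members are the limit sets of generic nets in $X$ that converge to $x$ (Definition~\ref{def:Xx}). They lie in the subgroup $N_x$ generated by $\overline X\cap\Gg_x^x$.

Given a family $\XX$ of subgroups of a group $\Gamma$, we call an amenable subgroup $Z\le\Gamma$ a \emph{witness} for $\XX$ if the equations
\[
\sum_{h\in H}b(gh)=0,\qquad g\in Z,\quad H\in\XX,\quad H\le Z,
\]
have no nonzero solution $b\in\C Z$. We compare two conditions, the first of which is due to Hume \cite{Hume1}.
\begin{enumerate}[leftmargin=4em]
\item[\Hum] For every $x\in X$, no nonzero $b\in\C\Gg_x^x$ sums to zero on each coset of each $H\in\XX(x)$.
\item[\Wit] For every $x\in X$, the family $\XX(x)$ has a witness.
\end{enumerate}

\begin{thmx}[Vanishing of singular ideals]\label{thmx:general}
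For every \'etale groupoid $\Gg$ the following are equivalent:
\begin{enumerate}
\item $\Gg$ satisfies \Wit;
\item the singular ideal of $C^*_{\red}(\Gg)$ is zero;
\item $J^P_{\sing}(\Gg,\sigma)=\{0\}$ for every $P$ and every $\sigma$.
\end{enumerate}
\end{thmx}

\begin{thmx}[The amenable case]\label{thmx:amenable}
Suppose that every $N_x$ is amenable. This holds if $\Gg$ has amenable isotropy groups, and if $\Gg$ is finitely non-Hausdorff. Then the conditions of Theorem~\ref{thmx:general} are equivalent to each of the following:
\begin{enumerate}[start=4]
\item $J^P_{\sing}(\Gg,\sigma)=\{0\}$ for some $P$ and some $\sigma$;
\item $\Cc(\Gg)\cap\Mz(\Gg)=\{0\}$;
\item $\Gg$ satisfies \Hum.
\end{enumerate}
If $\Gg$ is finitely non-Hausdorff, they are also equivalent to $\Mz(\Gg)=\{0\}$.
\end{thmx}

The last sentence recovers the vanishing theorem of \cite{KM}. That sentence, unlike the rest, can fail for infinite abelian $N_x$ (Example~\ref{ex:uniform}).

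Both theorems rest on the following result about groups. We write $\lambda$ for the regular representation and $\lambda_{\Gamma/H}$ for the quasi-regular representation on $\ell^2(\Gamma/H)$.

\begin{thmx}[Quasi-regular representations]\label{thmx:groups}
Let $\XX$ be a closed conjugation invariant family of subgroups of a discrete group $\Gamma$. Then $\bigoplus_{H\in\XX}\lambda_{\Gamma/H}$ weakly contains $\lambda$ if and only if $\XX$ has a witness. If $\Gamma$ is amenable, this happens if and only if $\bigoplus_{H\in\XX}\lambda_{\Gamma/H}$ is injective on $\C\Gamma$.
\end{thmx}

The main work is in the amenable case. A dimension count gives an invariant random subgroup that contains a given subgroup $Y$ with probability at most $1/|Y|$. We show that, in an infinite finitely generated group, such a random subgroup must lie in a proper subgroup with finitely many conjugates. This allows an induction on the support of an element of $\C\Gamma$. The Furstenberg boundary then reduces the general case to the amenable one.

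\subsection*{Simplicity}
For a countable self-similar groupoid action $(G,E)$ we use the groupoids $\Gg_{00}(G,E)\subseteq\Gg(G,E)$, the algebras $\OO^P(G,E)$, and the conditions \Evr, \Cyc\ and \Min\ of \cite{KM}. The first two conditions together say that $\Gg(G,E)$ is topologically free, and the third says that it is minimal.

\begin{corx}\label{corx:simple}
Let $\Gg$ be a second countable \'etale groupoid and let $\varnothing\neq P\subseteq[1,\infty]$.
\begin{enumerate}
\item If $\Gg$ is topologically free, then $C^*_{\red}(\Gg)$ is simple if and only if $\Gg$ is minimal and satisfies \Wit. In that case $F^P_{\red}(\Gg,\sigma)$ is simple for every $\sigma$.
\item If $\Gg$ is ample and amenable, then $F^P(\Gg)$ is simple if and only if the Steinberg algebra $A_\C(\Gg)$ is simple.
\item If $\Gg=\Gg(G,E)$ and $\Gg_{00}(G,E)$ is amenable, then $C_0(E^0)$ detects ideals in $\OO^P(G,E)$ if and only if \Evr, \Cyc\ and \Hum\ hold. Moreover, simplicity of $\OO^P(G,E)$ is equivalent to simplicity of $A_\C(\Gg)$, and to the conjunction of \Evr, \Cyc, \Min\ and \Hum.
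\end{enumerate}
\end{corx}

Part (3) is proved in \cite{KM} when every boundary path has finitely many inequivalent singular decompositions, for instance for contracting actions.

\begin{thmx}[Failure without amenability]\label{thmx:counter}
There is a self-similar action of the free group of rank six on a countable alphabet whose groupoid $\Gg$ has the following properties.
\begin{enumerate}
\item The Steinberg algebra $A_{\mathbb K}(\Gg)$ is simple for every field $\mathbb K$, and $\Gg$ is minimal, effective and satisfies \Hum.
\item If $1<\inf P\le\sup P<\infty$, then the singular ideal of $F^P_{\red}(\Gg)$ contains the characteristic function of a point. In particular, $C^*_{\red}(\Gg)$ is not simple.
\end{enumerate}
\end{thmx}

\subsection*{Organization of the paper}
Section~\ref{sec:dimension} constructs measures on spaces of subgroups, and Section~\ref{sec:irs} locates their supports. Theorem~\ref{thmx:groups} is proved in Section~\ref{sec:quasi}, and Theorems~\ref{thmx:general} and~\ref{thmx:amenable} in Section~\ref{sec:groupoid}. Section~\ref{sec:applications} contains the applications and examples.

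\section{Subgroups and dimensions}\label{sec:dimension}

\subsection{Dominated measures}
Let $\Gamma$ be a discrete group. Its subgroups form a compact space $\Sub(\Gamma)\subseteq\{0,1\}^\Gamma$, and \emph{invariant} always refers to conjugation. We denote by $L(\Gamma)$ the group von Neumann algebra and by $\tau$ its canonical trace. For $Z\le\Gamma$, the trace preserving expectation $E_Z\colon L(\Gamma)\to L(Z)$ restricts Fourier coefficients to $Z$.

For $b\in\C\Gamma$ we abbreviate $\lambda_{\Gamma/H}(b)\delta_H$ to $b\delta_H$. This vector is zero exactly when $b$ sums to zero on each coset $gH$. Hence
\[
O_b:=\{H\in\Sub(\Gamma): b\delta_H=0\}
\]
is clopen. Let $k(b)\in L(\Gamma)$ be the projection onto $\ker\lambda(b)$, and put $d(b):=\tau(k(b))$. Note that $d(b)=1$ only for $b=0$.

For a left ideal $I\subseteq\C\Gamma$ put $e(I):=\bigwedge_{b\in I}k(b)$. Since $k(b)\wedge k(c)=k(b^*b+c^*c)$, this is a decreasing limit, and so
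\begin{equation}\label{eq:inf}
\tau(e(I))=\inf_{b\in I}d(b).
\end{equation}
For $\YY\subseteq\Sub(\Gamma)$ we consider the left ideal and the projection
\[
I_\YY:=\{b\in\C\Gamma:\YY\subseteq O_b\},\qquad e_\YY:=e(I_\YY).
\]
The projection $e_\YY$ increases with $\YY$, and $ge_\YY g^{-1}=e_{g\YY g^{-1}}$. If $\YY$ is invariant, then $e_\YY$ is central and $I_\YY$ is the kernel of $\bigoplus_{H\in\YY}\lambda_{\Gamma/H}$ on $\C\Gamma$, because the stabiliser of $gH$ is $gHg^{-1}$. Finally, we write $\YY_Z:=\{H\in\YY:H\le Z\}$. So an amenable subgroup $Z$ is a witness for $\YY$ if and only if $I_{\YY_Z}\cap\C Z=\{0\}$.

\begin{definition}
A finite Radon measure $\mu$ on $\Sub(\Gamma)$ is \emph{dominated} if $\mu(O_b)\le d(b)$ for all $b\in\C\Gamma$.
\end{definition}

The dominated measures of a given mass that are carried by a closed invariant set form a compact convex $\Gamma$-space, possibly empty.

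\begin{lemma}\label{lem:dominated}
Let $\mu$ be dominated.
\begin{enumerate}
\item For every Borel set $\YY$ we have $\mu(\YY)\le\tau(e_\YY)$.
\item For every finite $B\subseteq\Gamma$ we have $\mu(\{H:B\subseteq H\})\le1/|\langle B\rangle|$, where $1/\infty=0$. In particular, the support of $\mu$ consists of locally finite subgroups.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from \eqref{eq:inf}. For (2), take $b=\sum_{g\in B}(1-g)^*(1-g)$. Then $O_b$ contains the open set $\{H:B\subseteq H\}$. The kernel of $\lambda(b)$ consists of the $\langle B\rangle$-invariant vectors, so $d(b)=1/|\langle B\rangle|$.
\end{proof}

\subsection{Existence for amenable groups}
The next lemma is a standard form of the dimension theory of amenable groups, cf. \cite{Elek} and \cite[Section 6.4]{Lueck}. We include the short proof.

\begin{lemma}\label{lem:flat}
If $\Gamma$ is countable and amenable, then $e(I\cap I')=e(I)\vee e(I')$ for all left ideals $I,I'\subseteq\C\Gamma$. In particular, $e_{\YY\cup\YY'}=e_\YY\vee e_{\YY'}$.
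\end{lemma}
\begin{proof}
Let $e\in L(\Gamma)$ be a projection and let $K\subseteq\Gamma$ be finite. Right multiplication by $e$ is a projection on $\ell^2(\Gamma)$ whose compression to $\C K$ has trace $\tau(e)|K|$. Therefore
\begin{equation}\label{eq:count}
\dim\{v\in\C K:ve=v\}\le\tau(e)|K|.
\end{equation}
Choose finite sets $K_n$ with $|K_ng\triangle K_n|/|K_n|\to0$ for all $g\in\Gamma$. We claim that
\begin{equation}\label{eq:folner}
\lim_n\dim(I\cap\C K_n)/|K_n|=1-\tau(e(I)).
\end{equation}
The upper bound is \eqref{eq:count} for $e=1-e(I)$. For the lower bound, take $b\in I$. Replacing $b$ by $b^*b$, we may assume $b=b^*$. Put $K_n'=\{g\in K_n:g\supp(b)\subseteq K_n\}$. The map $v\mapsto vb$ sends $\C K_n'$ into $I\cap\C K_n$, and the elements of its kernel satisfy $vk(b)=v$. By \eqref{eq:count} its rank is at least $(1-d(b))|K_n'|$. As $|K'_n|/|K_n|\to1$, the claim follows from \eqref{eq:inf}.

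We have $(I\cap\C K_n)+(I'\cap\C K_n)\subseteq(I+I')\cap\C K_n$ and $e(I+I')=e(I)\wedge e(I')$. So \eqref{eq:folner} gives
\[
\tau(e(I\cap I'))\le\tau(e(I))+\tau(e(I'))-\tau(e(I)\wedge e(I'))=\tau(e(I)\vee e(I')).
\]
Since $e(I\cap I')\ge e(I)\vee e(I')$, the two projections are equal.
\end{proof}

\begin{proposition}\label{prop:measure}
Let $\Gamma$ be countable and amenable, and let $\XX\subseteq\Sub(\Gamma)$ be closed and invariant. Then $\XX$ carries an invariant dominated measure $\mu$ of mass $\tau(e_\XX)$. If $\mu$ is concentrated on the union of Borel sets $\YY_1,\YY_2,\ldots\subseteq\XX$, then $e_\XX=\bigvee_ne_{\YY_n}$.
\end{proposition}
\begin{proof}
Put $r(\YY):=\tau(e_\YY)$. Then $r$ is monotone and $r(\varnothing)=0$. Lemma~\ref{lem:flat} and the inequality $e_{\YY\cap\YY'}\le e_\YY\wedge e_{\YY'}$ give
\[
r(\YY\cup\YY')+r(\YY\cap\YY')\le r(\YY)+r(\YY').
\]
We use the greedy construction for submodular functions \cite{Shapley}. Given $b_1,\dots,b_m$, let $\mathcal A_1,\dots,\mathcal A_l$ be the atoms of the partition of $\XX$ generated by the sets $O_{b_i}$. Put $\mathcal V_j=\mathcal A_1\cup\dots\cup\mathcal A_j$ and $\mathcal V_0=\varnothing$. Place the mass $r(\mathcal V_j)-r(\mathcal V_{j-1})$ at a point of $\mathcal A_j$. If $\mathcal U$ is a union of atoms and $\mathcal A_j\subseteq\mathcal U$, this mass is at most $r(\mathcal U\cap\mathcal V_j)-r(\mathcal U\cap\mathcal V_{j-1})$. Summing over $j$, we see that $\mathcal U$ has mass at most $r(\mathcal U)$. In particular, $O_{b_i}$ has mass at most $r(O_{b_i}\cap\XX)\le d(b_i)$. The total mass is $r(\XX)$.

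By compactness there is a dominated measure on $\XX$ of mass $r(\XX)$. By amenability there is an invariant one. For the last assertion, Lemmas~\ref{lem:dominated}(1) and~\ref{lem:flat} give
\[
\tau(e_\XX)=\lim_n\mu(\YY_1\cup\dots\cup\YY_n)\le\tau\Big(\bigvee_ne_{\YY_n}\Big),
\]
while $\bigvee_ne_{\YY_n}\le e_\XX$.
\end{proof}

\section{Invariant dominated measures}\label{sec:irs}

An infinite group is \emph{just infinite} if all its nontrivial normal subgroups have finite index. Such a group has no nontrivial finite normal subgroup. By Zorn's lemma, every infinite finitely generated group has a just infinite quotient.

We use one fact about weak mixing. If a unitary representation $U$ of a countable group on a separable space has no nonzero finite-dimensional subrepresentation, then $U_{h_n}\to0$ weakly for some sequence $(h_n)$; see \cite[Theorem 2.23]{KL}.

\begin{theorem}\label{thm:irs}
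Let $\Gamma$ be finitely generated, and let $M$ be a normal subgroup such that $Q=\Gamma/M$ is just infinite. Let $\ZZ$ consist of $M$ and the proper finite index subgroups of $\Gamma$ that contain $M$. If $\mu$ is an invariant dominated measure, then $\mu$-almost every subgroup is contained in a member of $\ZZ$.
\end{theorem}
\begin{proof}
The family $\ZZ$ is countable. So the subgroups contained in no member of $\ZZ$ form an invariant Borel set $\Omega$. Suppose that $\mu(\Omega)>0$. Let $U$ be the representation of $\Gamma$ on $L^2(\Omega,\mu)$. Let $\Pi_M$ and $\Pi_\Gamma$ be the conditional expectations onto the $M$-invariant and the $\Gamma$-invariant functions. Write $\bar g$ for the image of $g$ in $Q$.

\emph{Step 1. There is a sequence $(h_n)$ in $\Gamma$ with $\Pi_MU_{h_n}\to\Pi_\Gamma$ weakly.}
The projection $\Pi_M$ commutes with $U$. So it suffices to show that $\Gamma$ acts trivially on every finite-dimensional invariant space $V$ of $M$-invariant functions. A basis of $V$ defines a measurable map $v\colon\Omega\to\C^d$ and a representation $\rho\colon\Gamma\to GL_d(\C)$, trivial on $M$, such that
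\[
v(hHh^{-1})=\rho(h)v(H)\qquad\text{for all $h\in\Gamma$ and almost all $H$.}
\]
Fix such an $H$. Taking $h\in H$ shows that $H$ fixes $v(H)$.

Assume that $\rho(g)v(H)\ne v(H)$ for some $g\in\Gamma$. We argue as in Malcev's theorem. The entries of $v(H)$ and of the matrices in $\rho(\Gamma)$ generate a finitely generated subring of $\C$. Its maximal ideals have finite index and zero intersection, so $\rho(g)v(H)\ne v(H)$ modulo one of them. The stabiliser of $v(H)$ modulo this ideal is a proper finite index subgroup containing $M$ and $H$. This contradicts $H\in\Omega$. Hence $v$ is invariant, as required.

\emph{Step 2. Choice of generators.}
Let $q_g$ be the characteristic function of $\{H\in\Omega:g\in H\}$, so that $U_hq_g=q_{hgh^{-1}}$. The function $f_g:=\Pi_\Gamma q_g$ depends only on the conjugacy class of $g$, and $q_g=0$ almost everywhere on $\{f_g=0\}$. Thus, for almost every $H\in\Omega$, the set $\{g:f_g(H)>0\}$ contains all conjugates of $H$.

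The normal closure of the image of $H$ in $Q$ is nontrivial, hence of finite index, hence equal to $Q$, by the definition of $\Omega$. As $Q$ is finitely generated and $\Gamma$ has countably many finite subsets, we find a finite set $S\subseteq\Gamma$ whose image generates $Q$, a number $c>0$, and a set $W_0\subseteq\Omega$ of positive measure on which $f_s\ge c$ for all $s\in S$.

Let $W\subseteq W_0$ have positive measure and let $s\in S$. By Step~1, for all large $n$ the integral of $\Pi_MU_{h_n}q_s$ over $W$ exceeds $\frac c2\mu(W)$. This function lies in the closed convex hull of $\{U_{mh_n}q_s:m\in M\}$. Therefore, for all large $n$, there is $g\in\Gamma$ with
\begin{equation}\label{eq:step}
\bar g=\bar h_n\bar s\bar h_n^{-1}\qquad\text{and}\qquad\mu(\{H\in W:g\in H\})>\tfrac c2\mu(W).
\end{equation}

\emph{Step 3. A chain of finite subgroups.}
We construct finite sets $\varnothing=B_0\subseteq B_1\subseteq\cdots$ in $\Gamma$ such that $W_k:=\{H\in W_0:B_k\subseteq H\}$ has measure at least $(c/2)^{k|S|}\mu(W_0)$. By Lemma~\ref{lem:dominated}(2), the image $Y_k$ of $\langle B_k\rangle$ in $Q$ then satisfies
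\begin{equation}\label{eq:growth}
|Y_k|\le(2/c)^{k|S|}/\mu(W_0).
\end{equation}
Suppose that $B_k$ is given. The group $Y_k$ has finitely many subgroups. So there is an infinite set $\mathcal N\subseteq\N$ such that, for each $s\in S$ and $C\le Y_k$, whether $\bar h_n\bar s\bar h_n^{-1}$ normalises $C$ is independent of $n\in\mathcal N$. Starting from $W_k$, apply \eqref{eq:step} once for each $s\in S$, each time with $n\in\mathcal N$ and with $W$ the set produced by the previous application. Adding the resulting elements $g_s$ to $B_k$ gives $B_{k+1}$.

Let $C$ be the largest subgroup of $Y_k$ that is normal in $Y_{k+1}$. Each $\bar g_s$ normalises $C$. By the choice of $\mathcal N$, for any fixed $n\in\mathcal N$ all the elements $\bar h_n\bar s\bar h_n^{-1}$, $s\in S$, normalise $C$. They generate $Q$. So $C$ is a finite normal subgroup of $Q$, and it is trivial.

Hence $Y_k$ acts faithfully on $Y_{k+1}/Y_k$. With $m_k:=[Y_{k+1}:Y_k]$ we get $|Y_k|\le m_k!$. If $m_k=1$, then $Y_{k+1}=C$ is trivial, and so is every $\bar s$, which is absurd. Thus $|Y_k|\ge2^k$, and therefore $m_k\to\infty$. Then $|Y_k|=m_0\cdots m_{k-1}$ grows faster than any exponential, contrary to \eqref{eq:growth}.
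\end{proof}

\section{Quasi-regular representations}\label{sec:quasi}

\subsection{Amenable groups}
Let $\Delta(\Gamma)$ be the normal subgroup of elements with finite conjugacy class. The Fourier coefficients of a central element of $L(\Gamma)$ are square summable and constant on conjugacy classes. So the centre of $L(\Gamma)$ lies in $L(\Delta(\Gamma))$. The central element $z$ below is needed to make the induction work.

\begin{proposition}\label{prop:positivity}
Let $\Gamma$ be amenable and let $\XX\subseteq\Sub(\Gamma)$ be closed and invariant. Let $a=a^*\in\C\Gamma$ satisfy $\lambda_{\Gamma/H}(a)\ge0$ for all $H\in\XX$. Then $\tau(az)\ge0$ for every positive central $z\in L(\Gamma)$ with $I_\XX z=\{0\}$.
\end{proposition}
\begin{proof}
We use induction on the number $n$ of cosets of $\Delta(\Gamma)$ that meet $\supp(a)$, for all $\Gamma,\XX,a,z$ at once. If $n=0$, then $a=0$. Let $n\ge1$.

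\emph{Step 1. We may assume that $\supp(a)$ generates $\Gamma$.}
Let $D=\langle\supp(a)\rangle$ and $\XX'=\{H\cap D:H\in\XX\}$. This family is closed and $D$-invariant. The representation $\lambda_{D/H\cap D}$ is contained in $\lambda_{\Gamma/H}|_D$, so it is positive on $a$. The ideal $I_{\XX'}$ of $\C D$ equals $I_\XX\cap\C D$. Hence it annihilates $E_D(z)$, which is positive and central in $L(D)$. Also $\tau(az)=\tau(aE_D(z))$. Finally, $\Delta(\Gamma)\cap D\le\Delta(D)$, so $n$ does not increase on passing to $D$.

From now on $\Gamma=\langle\supp(a)\rangle$ and $\Delta=\Delta(\Gamma)$. Let $\mu$ be as in Proposition~\ref{prop:measure}. The assumption on $z$ means that $z=e_\XX z$.

\emph{Step 2. The case when $\Gamma/\Delta$ is finite.}
Then $\Delta$ is finitely generated, so its centre has finite index. Thus $\Gamma$ is virtually abelian, and its locally finite subgroups are finite. By Lemma~\ref{lem:dominated}(2), $\mu$ is concentrated on the countably many finite members of $\XX$. For finite $H$ we have $e_{\{H\}}=p_H:=|H|^{-1}\sum_{h\in H}h$. So $e_\XX$ is the supremum of the projections $p_H$ over the finite $H\in\XX$.

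The restriction of $\lambda$ to $\ell^2(\Gamma)p_H$ is equivalent to $\lambda_{\Gamma/H}$. Hence the negative part $a_-\in L(\Gamma)$ of $a$ satisfies $a_-p_H=0$ for these $H$. It follows that $a_-z=0$ and $az\ge0$.

\emph{Step 3. The case when $\Gamma/\Delta$ is infinite.}
Choose a normal subgroup $M\supseteq\Delta$ with $\Gamma/M$ just infinite, and let $\ZZ$ be as in Theorem~\ref{thm:irs}. Put $e_Z:=e_{\XX_Z}$ for $Z\in\ZZ$. Theorem~\ref{thm:irs} and Proposition~\ref{prop:measure} give $e_\XX=\bigvee_{Z\in\ZZ}e_Z$.

Fix $Z\in\ZZ$. The family $\XX_Z$ is closed and $Z$-invariant; let $I^Z:=I_{\XX_Z}\cap\C Z$ be its ideal in $\C Z$. Splitting elements of $\C\Gamma$ along the cosets $gZ$ shows that $I_{\XX_Z}=\C\Gamma\cdot I^Z$. Hence $e_Z=\bigwedge_{b\in I^Z}k(b)$ lies in $L(Z)$. It is central there, and $I^Ze_Z=\{0\}$.

For $H\in\XX_Z$, the operator $\lambda_{Z/H}(E_Z(a))$ is the compression of $\lambda_{\Gamma/H}(a)$ to $\ell^2(Z/H)$, so it is positive. Since $\Delta\le Z\ne\Gamma$ and $\supp(a)$ generates $\Gamma$, the support of $E_Z(a)$ meets fewer than $n$ cosets of $\Delta$, and hence fewer than $n$ cosets of $\Delta(Z)\supseteq\Delta$. If $y$ is positive and central in $L(\Gamma)$, then $y\in L(\Delta)\subseteq L(Z)$. The induction hypothesis therefore applies to $Z$, $\XX_Z$, $E_Z(a)$ and $ye_Z$, and gives
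\begin{equation}\label{eq:piece}
\tau(aye_Z)=\tau(E_Z(a)ye_Z)\ge0.
\end{equation}

The countable family $\ZZ$ is a union of finite conjugacy classes. Choose summable weights $t_Z>0$ that are constant on these classes. Then $w:=\sum_{Z\in\ZZ}t_Ze_Z$ is positive and central in $L(\Gamma)$, with support projection $e_\XX$. Summing \eqref{eq:piece} for $y=z(w+\varepsilon)^{-1}$ gives $\tau(azw(w+\varepsilon)^{-1})\ge0$. Letting $\varepsilon\to0$, we get $\tau(az)=\tau(aze_\XX)\ge0$.
\end{proof}

\begin{theorem}\label{thm:amenable}
Let $\Gamma$ be amenable and let $\XX\subseteq\Sub(\Gamma)$ be nonempty, closed and invariant. Then
\[
\|\lambda(c)e_\XX\|\le\sup_{H\in\XX}\|\lambda_{\Gamma/H}(c)\|\qquad\text{for all }c\in\C\Gamma.
\]
In particular, if $I_\XX=\{0\}$, then $\bigoplus_{H\in\XX}\lambda_{\Gamma/H}$ is faithful on $C^*(\Gamma)=C^*_{\red}(\Gamma)$.
\end{theorem}
\begin{proof}
Let $m$ be the supremum and let $b\in\C\Gamma$. Proposition~\ref{prop:positivity}, with $a=b^*(m^2-c^*c)b$ and $z=e_\XX$, gives $\|cbe_\XX\|_2\le m\|be_\XX\|_2$. The vectors $be_\XX$ are dense in the range of $e_\XX$.
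\end{proof}

\subsection{Arbitrary groups}
In this subsection $\Gamma$ is any discrete group and $\XX\subseteq\Sub(\Gamma)$ is nonempty, closed and invariant.

We need three properties of the Furstenberg boundary $\partial\Gamma$. The orbit closure of each probability measure on $\partial\Gamma$ contains a point mass. There is a continuous equivariant map from $\partial\Gamma$ to any nonempty compact convex $\Gamma$-space \cite[Chapter III]{Glasner}. The point stabilisers are amenable \cite[Proposition 2.7]{BKKO}. The barycentre argument below adapts the one used for amenable invariant random subgroups in \cite{BDL}.

\begin{proposition}\label{prop:boundary}
If $\XX$ carries a dominated probability measure, then $\XX$ has a witness.
\end{proposition}
\begin{proof}
Let $\xi\mapsto\mu_\xi$ be a continuous equivariant map from $\partial\Gamma$ to the dominated probability measures on $\XX$. Consider the compact $\Gamma$-space
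\[
\mathcal P=\{(H,\nu)\in\XX\times\Prob(\partial\Gamma):H\text{ fixes }\nu\}.
\]
Its image in $\XX$ contains every amenable member of $\XX$. By Lemma~\ref{lem:dominated}(2) it contains the support of each $\mu_\xi$. So the set $\mathcal C$ of pairs $(\xi,\theta)\in\partial\Gamma\times\Prob(\mathcal P)$ such that $\theta$ has first marginal $\mu_\xi$ is nonempty. It is also compact and invariant. Let $\beta(\theta)\in\Prob(\partial\Gamma)$ be the barycentre of the second marginal of $\theta$.

The map $(\xi,\theta)\mapsto\frac12(\delta_\xi+\beta(\theta))$ on $\mathcal C$ is continuous and equivariant, so its image contains a point mass. Thus $\beta(\theta)=\delta_\xi$ for some $(\xi,\theta)\in\mathcal C$. As $\delta_\xi$ is an extreme point, $\theta$ is concentrated on pairs $(H,\delta_\xi)$. This means that $\mu_\xi(\XX_Z)=1$, where $Z$ is the amenable stabiliser of $\xi$. If $b\in I_{\XX_Z}$, then $d(b)\ge\mu_\xi(O_b)=1$, and so $b=0$.
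\end{proof}

\begin{lemma}\label{lem:dual}
If $\XX$ has no witness, then there are $b_1,\dots,b_m\in\C\Gamma$ and $t_1,\dots,t_m\ge0$ with
\[
\sum_it_i1_{O_{b_i}}\ge1\ \text{ on }\XX\qquad\text{and}\qquad\sum_it_id(b_i)<1.
\]
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:boundary} and compactness, there are $b_1,\dots,b_m$ such that the compact convex set $\{(\mu(O_{b_i}))_i:\mu\in\Prob(\XX)\}$ does not meet $\prod_i(-\infty,d(b_i)]$. A strictly separating functional has nonnegative coefficients $t_i$. Rescale it so that its minimum on the first set is $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx:groups}]
We may assume that $\XX$ is nonempty. Suppose that $Z$ is a witness. By Theorem~\ref{thm:amenable}, $\bigoplus_{H\in\XX_Z}\lambda_{Z/H}$ weakly contains the regular representation of $Z$. Inducing to $\Gamma$ gives the required weak containment.

Suppose that there is no witness, and take $b_i,t_i$ from Lemma~\ref{lem:dual}. For small $\varepsilon>0$, the elements $c_i=(1-\varepsilon b_i^*b_i)^n$ are positive contractions in every unitary representation. Let $H\in\XX$. The operator $\lambda_{\Gamma/H}(c_i)$ fixes $\delta_{gH}$ whenever $gHg^{-1}\in O_{b_i}$. So it dominates the projection $Q_i$ onto the closed span of these vectors. Hence $\lambda_{\Gamma/H}(\sum_it_ic_i)\ge\sum_it_iQ_i\ge1$. On the other hand, $\tau(c_i)\to d(b_i)$ as $n\to\infty$. Thus $\tau(\sum_it_ic_i)<1$ for large $n$, and $\lambda$ is not weakly contained.

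Finally, weak containment of $\lambda$ implies $I_\XX=\{0\}$. If $\Gamma$ is amenable and $I_\XX=\{0\}$, then $\Gamma$ is a witness.
\end{proof}

\begin{remark}
The proof shows that weak containment is also equivalent to the existence of a dominated probability measure on $\XX$. So it depends only on the locally finite members of $\XX$. A reduction to locally finite subgroups, and the idea of spreading the trace over $\XX$, also appear in \cite{Hume2}.
\end{remark}

\section{The groupoid analysis}\label{sec:groupoid}

Let $\Gg$ be an \'etale groupoid with locally compact Hausdorff unit space $X$, range map $\rg$ and source map $\sr$. Put $\Gg_x=\sr^{-1}(x)$. Bisections are open. For a bisection $U$ and $y\in\sr(U)$, we write $Uy$ for the arrow in $U$ with source $y$.

The space $\Cc(\Gg)$ is spanned by the spaces $C_c(U)$, for bisections $U$, with functions extended by zero. A function on $\Gg$ is \emph{singular} if its zero set is dense. The singular functions in the uniform closure of $\Cc(\Gg)$ form $\Mz(\Gg)$.

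For a normalised continuous $2$-cocycle $\sigma$ and $p\in[1,\infty]$, the regular representation on $\ell^p(\Gg)$ is
\[
(\Lambda_p(f)\xi)(\gamma)=\sum_{\alpha\beta=\gamma}f(\alpha)\xi(\beta)\sigma(\alpha,\beta).
\]
The algebra $F^P_{\red}(\Gg,\sigma)$ is the completion of $\Cc(\Gg)$ in the norm $\sup_{p\in P}\|\Lambda_p(f)\|$. It embeds contractively into the uniform closure of $\Cc(\Gg)$, and its singular elements form the ideal $J^P_{\sing}(\Gg,\sigma)$; see \cite{BKM} and \cite[Section 2]{KM}. We omit $\sigma$ when it is trivial, so that $F^{\{2\}}_{\red}(\Gg)=C^*_{\red}(\Gg)$.

\subsection{Limit subgroups}
The families $\XX(x)$ were introduced in \cite{Hume1} by means of nets of Hausdorff points. We use filters instead, which avoids countability assumptions.

A \emph{generic filter at $x\in X$} is a maximal filter $\uu$ of nonempty open subsets of $X$ that contains all open neighbourhoods of $x$. By maximality, an open set either belongs to $\uu$ or is disjoint from a member of $\uu$.

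\begin{definition}\label{def:Xx}
Let $H_\uu$ be the set of $g\in\Gg_x^x$ such that $U\cap X\in\uu$ for some bisection $U\ni g$. Put $\XX(x):=\{H_\uu:\uu\text{ is a generic filter at }x\}$.
\end{definition}

Two bisections through $g$ agree over a neighbourhood of $x$, so the choice of $U$ does not matter. In particular, $H_\uu\subseteq\overline X$. The relations $U\cap V\cap X\subseteq UV$ and $U^{-1}\cap X=U\cap X$ show that $H_\uu$ is a subgroup of $N_x$. For $\gamma,\eta\in\Gg_x$ and bisections $U\ni\gamma$, $V\ni\eta$, we have
\begin{equation}\label{eq:coset}
\sr(U\cap V)\in\uu\iff\eta\in\gamma H_\uu.
\end{equation}
Indeed, if $\rg(\gamma)=\rg(\eta)$, this follows from $\sr(U\cap V)=U^{-1}V\cap X$. Otherwise both sides fail, because $X$ is Hausdorff.

The family $\XX(x)$ is invariant: a bisection through $g\in\Gg_x^x$ transports $\uu$ to a generic filter with group $gH_\uu g^{-1}$. It is also closed. To see this, let $H$ lie in its closure, and choose bisections $U_g\ni g$ for $g\in\Gg_x^x$. Consider the open neighbourhoods of $x$, the sets $U_g\cap X$ for $g\in H$, and the sets $X\setminus\overline{U_g\cap X}$ for $g\notin H$. Any finitely many of them lie in a common generic filter. So all of them lie in one generic filter $\uu$, and $H_\uu=H$.

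The next lemma is a variant of the limit formula of Khoshkam and Skandalis \cite{KS}.

\begin{lemma}\label{lem:limit}
Let $f\in\Cc(\Gg)$ and let $f_0$ be singular. For all $\gamma\in\Gg_x$ and $H\in\XX(x)$,
\[
\Big|\sum_{h\in H}f(\gamma h)\Big|\le\|f-f_0\|_\infty.
\]
\end{lemma}
\begin{proof}
Write $H=H_\uu$ and choose a bisection $U\ni\gamma$. Every member of $\uu$ contains a point $y\in\sr(U)$ with $f_0(Uy)=0$. So it suffices to show that $f(Uy)$ tends to $\sum_{h\in H}f(\gamma h)$ along $\uu$. By linearity we may assume that $f\in C_c(V)$ for a bisection $V$.

If $\sr(U\cap V)\notin\uu$, then $f(Uy)=0$ on a member of $\uu$, and $\gamma H\cap V=\varnothing$ by \eqref{eq:coset}. If $\sr(U\cap V)\in\uu$, then on this set $f(Uy)=\tilde f(y)$, where $\tilde f=f\circ(\sr|_V)^{-1}\in C_c(X)$. The limit is then $\tilde f(x)$. If $x\notin\sr(V)$, both this number and the sum are zero. If $x\in\sr(V)$, then $\gamma H\cap V=\{Vx\}$ by \eqref{eq:coset}, and the sum is $f(Vx)=\tilde f(x)$.
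\end{proof}

\begin{lemma}\label{lem:pattern}
Let $F\subseteq\Gg_x^x$ be finite, and choose bisections $U_g\ni g$ for $g\in F$. There are an open neighbourhood $V\subseteq\bigcap_g\sr(U_g)$ of $x$ and a closed nowhere dense set $C\subseteq X$ with the following property. For each $y\in V\setminus C$ there is $H\in\XX(x)$ such that
\[
U_gy=U_{g'}y\iff gH=g'H,\qquad g,g'\in F.
\]
\end{lemma}
\begin{proof}
Let $C$ be the union of the boundaries of the open sets $\sr(U_g\cap U_{g'})$, and let $W=\bigcap_g\sr(U_g)$. The equivalence relation $U_gy=U_{g'}y$ on $F$ is locally constant in $y\in W\setminus C$. So $W\setminus C$ splits into finitely many open sets $W_R$, indexed by these relations $R$. Obtain $V$ by removing from $W$ those closures $\overline{W_R}$ that do not contain $x$. If $x\in\overline{W_R}$, then $W_R$ belongs to a generic filter $\uu$ at $x$. By \eqref{eq:coset}, $R$ is the coset relation of $H_\uu$.
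\end{proof}

The following is known \cite{BGHL,Hume1}. We prove it for the present definition of $\XX(x)$.

\begin{lemma}\label{lem:hum}
Condition \Hum\ is equivalent to $\Cc(\Gg)\cap\Mz(\Gg)=\{0\}$. For ample $\Gg$ it is also equivalent to $A_\C(\Gg)\cap\Mz(\Gg)=\{0\}$.
\end{lemma}
\begin{proof}
Let $f\in\Cc(\Gg)$ be singular and let $\gamma\in\Gg_x$. By Lemma~\ref{lem:limit} with $f_0=f$, the element $\sum_{g\in\Gg_x^x}f(\gamma g)g$ lies in $I_{\XX(x)}$. So \Hum\ forces $f(\gamma)=0$.

Conversely, let $0\ne b\in I_{\XX(x)}$. Apply Lemma~\ref{lem:pattern} to $F=\supp(b)$. Choose $\varphi\in C_c(V)$ with $\varphi(x)=1$, locally constant if $\Gg$ is ample. The function $\sum_gb(g)(\varphi\circ\sr)1_{U_g}$ agrees with $b$ on $\Gg_x^x$ and vanishes outside the nowhere dense set $\sr^{-1}(C)$.
\end{proof}

\subsection{Sufficiency of a witness}

\begin{proposition}\label{prop:sufficient}
Let $Z$ be a witness for $\XX(x)$ and let $\gamma\in\Gg_x$. Suppose that $f_n\in\Cc(\Gg)$ converge uniformly to a singular function $f$, and that $a_n:=\sum_{g\in Z}f_n(\gamma g)g$ converge in $C^*_{\red}(Z)$. Then $f(\gamma)=0$.
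\end{proposition}
\begin{proof}
Let $a=\lim_na_n$. As $Z$ is amenable, its quasi-regular representations extend to $C^*_{\red}(Z)$. For $H\in\XX(x)_Z$ and $g\in Z$, Lemma~\ref{lem:limit} gives
\[
|\langle\lambda_{Z/H}(a_n)\delta_H,\delta_{gH}\rangle|=\Big|\sum_{h\in H}f_n(\gamma gh)\Big|\le\|f_n-f\|_\infty\longrightarrow0.
\]
So $\lambda_{Z/H}(a)\delta_H=0$ for all $H\in\XX(x)_Z$. This family is $Z$-invariant, and therefore $\lambda_{Z/H}(a)=0$ for all its members. Theorem~\ref{thm:amenable} gives $a=0$, and $f(\gamma)=\tau(a)=0$.
\end{proof}

\subsection{Necessity of a witness}

\begin{proposition}\label{prop:necessary}
If $\XX(x)$ has no witness for some $x\in X$, then $C^*_{\red}(\Gg)$ contains a nonzero singular element.
\end{proposition}
\begin{proof}
Put $\Gamma=\Gg_x^x$ and take $b_i,t_i$ from Lemma~\ref{lem:dual}. Apply Lemma~\ref{lem:pattern} to $F=\bigcup_i\supp(b_i)$. Choose real functions $\psi,\varphi\in C_c(V)$ with $\varphi(x)=1$ and $\psi=1$ on the support of $\varphi$. Put
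\[
\tilde b_i=\sum_{g\in F}b_i(g)(\psi\circ\sr)1_{U_g},\qquad c_i=(1-\varepsilon\tilde b_i^*\tilde b_i)^n,\qquad f=\varphi\Big(\sum_it_ic_i-1\Big)\varphi.
\]
Here $\varepsilon>0$ is so small that $\varepsilon\|\tilde b_i\|^2\le1$ for all $i$. Thus the $c_i$ are positive contractions in the unitisation of $C^*_{\red}(\Gg)$, and $f=f^*\in\Cc(\Gg)$.

The subspace $\ell^2(\Gamma)\subseteq\ell^2(\Gg)$ reduces $\tilde b_i$ and $\varphi$, which act on it as $\lambda(b_i)$ and $1$. Hence
\[
f(x)=\sum_it_i\tau\big((1-\varepsilon b_i^*b_i)^n\big)-1\longrightarrow\sum_it_id(b_i)-1<0
\]
as $n\to\infty$. Fix $n$ with $f(x)<0$. Then the negative part $f_-\in C^*_{\red}(\Gg)$ is nonzero. We show that it is singular.

Let $\Gg'$ be the subgroupoid generated by $X$ and the bisections $U_g$, $g\in F$. It is a countable union of bisections, so the $\Gg'$-saturation $C'$ of $C$ is meagre. Let $y\in X\setminus C'$. The space $\ell^2(\Gg'_y)$ reduces $\tilde b_i$ and $\varphi$. Let $Q_i$ be the projection onto the closed span of those $\delta_\eta$, $\eta\in\Gg'_y$, that are annihilated by $\tilde b_i$. Then $c_i\ge Q_i$ on $\ell^2(\Gg'_y)$.

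Let $\eta\in\Gg_y'$ satisfy $\varphi(\rg(\eta))\ne0$. Then $\rg(\eta)\in V\setminus C$; let $H\in\XX(x)$ be the subgroup given by Lemma~\ref{lem:pattern} at this point. Whenever $H\in O_{b_i}$ we have
\[
\tilde b_i\delta_\eta=\sum_{g\in F}b_i(g)\delta_{(U_g\rg(\eta))\eta}=0.
\]
So the diagonal operator $\sum_it_iQ_i$ has entry at least $1$ at $\eta$. It follows that $f\ge\varphi(\sum_it_iQ_i-1)\varphi\ge0$ on $\ell^2(\Gg'_y)$. In particular, $f_-\delta_y=0$, which says that the function $f_-$ vanishes on $\Gg_y$. By Baire's theorem, $\sr^{-1}(X\setminus C')$ is dense in $\Gg$.
\end{proof}

\subsection{Proofs of the main theorems}
We use Herz's inequality \cite[Theorem C]{Herz}. If $Z$ is an amenable group and $b\in\C Z$, then the norm of $\lambda(b)$ on $\ell^2(Z)$ is at most its norm on $\ell^p(Z)$, for every $p\in[1,\infty]$. For $p=1,\infty$ this is trivial.

\begin{proof}[Proof of Theorem~\ref{thmx:general}]
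The implication (3)$\Rightarrow$(2) is trivial, and (2)$\Rightarrow$(1) is Proposition~\ref{prop:necessary}.

Assume (1). Let $f\in J^P_{\sing}(\Gg,\sigma)$ be the limit of $f_n\in\Cc(\Gg)$, and let $\gamma\in\Gg_x$. Choose a witness $Z$ for $\XX(x)$. Then $Z\cap N_x$ is a witness too, so we may assume that $Z\le N_x$.

By continuity and normalisation, $\sigma(\eta,h)=1$ for all $\eta\in\Gg_x$ and $h\in\overline X\cap\Gg_x^x$. The cocycle identity extends this to all $h\in N_x$. Hence, for $f'\in\Cc(\Gg)$ and $p\in P$, the corner of $\Lambda_p(f')$ from $\ell^p(Z)$ to $\ell^p(\gamma Z)\cong\ell^p(Z)$ is left convolution by $\sum_{g\in Z}f'(\gamma g)g$. By Herz's inequality, the norm of this element in $C^*_{\red}(Z)$ is at most $\|\Lambda_p(f')\|$. So the sequence $(a_n)$ in Proposition~\ref{prop:sufficient} is Cauchy, and $f(\gamma)=0$. Thus $f=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx:amenable}]
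The implications (3)$\Rightarrow$(4)$\Rightarrow$(5) are clear, and (5)$\Rightarrow$(6) is Lemma~\ref{lem:hum}. If (6) holds, then the amenable group $N_x$ is a witness for $\XX(x)$, which gives (1).

Let $\Gg$ be finitely non-Hausdorff. Then $\overline X\cap\Gg_x^x$ is finite, and it is closed under conjugation and powers. By Dietzmann's lemma it generates a finite group. So $N_x$ is finite, and the second convergence in Proposition~\ref{prop:sufficient} is automatic for $Z=N_x$. Thus (6) implies $\Mz(\Gg)=\{0\}$, which in turn implies (5).
\end{proof}

\section{Simplicity and self-similar actions}\label{sec:applications}

\subsection{Simplicity criteria}
For second countable $\Gg$ we use the following known facts.
\begin{enumerate}[label=(F\arabic*)]
\item The kernel of $F^P_{\red}(\Gg,\sigma)\to F^P_{\ess}(\Gg,\sigma)$ is $J^P_{\sing}(\Gg,\sigma)$, a proper ideal. If it is zero and $\Gg$ is topologically free, then $F^P_{\red}(\Gg,\sigma)$ is simple if and only if $\Gg$ is minimal. The full algebra $F^P(\Gg)$ is simple if and only if $\Gg$ is minimal and topologically free and $F^P(\Gg)\to F^P_{\ess}(\Gg)$ is injective. See \cite{BKM} and \cite[Section 2]{KM}.
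\item If $\Gg$ is amenable, then its isotropy groups are amenable, and $F^P(\Gg)=F^P_{\red}(\Gg)$. For the equality see \cite[Theorem 6.19]{GL} and \cite[Section 2]{KM}.
\item For ample $\Gg$, the algebra $A_\C(\Gg)$ is simple if and only if $\Gg$ is minimal and topologically free and $A_\C(\Gg)\cap\Mz(\Gg)=\{0\}$. In that case $\Gg$ is effective \cite{SS}.
\item The groupoid $\Gg(G,E)$ is amenable if $\Gg_{00}(G,E)$ is \cite[Theorem 2.18]{MiS}. We have $\OO^P(G,E)\cong F^P(\Gg(G,E))$. The subalgebra $C_0(E^0)$ detects ideals in it if and only if \Evr\ and \Cyc\ hold and $\OO^P(G,E)\to\OO^P_{\ess}(G,E)$ is injective \cite[Section 9]{KM}.
\end{enumerate}

\begin{proof}[Proof of Corollary~\ref{corx:simple}]
Part (1) follows from (F1) and Theorem~\ref{thmx:general}. If $\Gg$ is amenable, then (F1), (F2) and Theorem~\ref{thmx:amenable} show that $F^P(\Gg)\to F^P_{\ess}(\Gg)$ is injective exactly when \Hum\ holds. Together with Lemma~\ref{lem:hum}, (F1) and (F3), this gives (2). Adding (F4) gives (3).
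\end{proof}

\subsection{A simple Steinberg algebra with a non-simple completion}
Let $\Gamma=\Gamma_1*\Gamma_2*\Gamma_3$, where each $\Gamma_i$ is free of rank two. Let $|g|$ denote word length with respect to the six free generators.

\begin{lemma}\label{lem:trees}
For each $w\in\Gamma$ there is a countable $\Gamma$-set $\Omega_w$ with a base point $o$ such that:
\begin{enumerate}
\item each $\Gamma_i$-orbit is free or a single point;
\item each point is fixed by some $\Gamma_i$;
\item if $go=wo$ and $|g|\le|w|$, then $g=w$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $w=1$ take one point. Otherwise write $w=w_n\cdots w_1$ with $1\ne w_j\in\Gamma_{i_j}$ and $i_j\ne i_{j+1}$. Take copies $D_j$ of $\Gamma_{i_j}$, and identify $w_j\in D_j$ with $1\in D_{j+1}$. Copies of the same group remain disjoint. Let $\Gamma_i$ act by left translation on the copies of $\Gamma_i$ and fix all other points. Then (1) holds. So does (2), because each point lies in at most two copies.

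With its loops deleted, the Schreier graph is a tree, made of Cayley trees joined at single points. The word $w$ traces the geodesic of length $|w|$ from $o:=1\in D_1$ to $wo$. Any path of length at most $|w|$ between these points is that geodesic. This gives (3).
\end{proof}

Let the alphabet $A$ be the disjoint union of countably infinitely many copies of each $\Omega_w$. Let $E$ be the graph with one vertex and edge set $A$. The action of $\Gamma$ on $A$, with trivial sections $g|_a=1$, is self-similar. Put $\Gg=\Gg(\Gamma,E)$.

The unit space consists of all finite and infinite words in $A$. The empty word $\varnothing$ is not isolated. The germs of elements of $\Gamma$ at $\varnothing$ are pairwise distinct, while the germ of $g$ at a word beginning with $a$ is a unit exactly when $ga=a$. The algebra $A_{\mathbb K}(\Gg)$ is spanned by the characteristic functions $T_\alpha W_gT_\beta^*$ of the standard bisections, where $\alpha,\beta$ are finite words and $g\in\Gamma$. They satisfy
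\[
T_a^*T_b=\delta_{a,b}1,\qquad W_gW_h=W_{gh},\qquad W_gT_a=T_{ga}.
\]
Self-similar actions on infinite alphabets were used to study singular ideals in \cite{SS,MaS}. The averaging in the second half of the next proof is the scattering technique of \cite{MaS}.

\begin{proof}[Proof of Theorem~\ref{thmx:counter}]
(1) Let $0\ne f\in A_{\mathbb K}(\Gg)$. Write $f=\sum c(\alpha',g,\beta')T_{\alpha'}W_gT_{\beta'}^*$, a finite sum over distinct triples with nonzero coefficients. Choose a triple $(\alpha,w,\beta)$ in this sum with $|\beta|$ minimal and, for these $\alpha$ and $\beta$, with $|w|$ maximal. Choose a copy of $\Omega_w$ that contains no letter of any $\alpha'$ or $\beta'$. Let $a$ be its base point.

If $\beta'$ is comparable with $\beta a$, then it is a prefix of $\beta$, and so $\beta'=\beta$. Therefore
\[
fT_{\beta a}=\sum c(\alpha',g,\beta)T_{\alpha'(ga)}.
\]
In each word $\alpha'(ga)$, only the last letter belongs to the chosen copy. So two such words are comparable only if they are equal. By Lemma~\ref{lem:trees}(3),
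\[
T^*_{\alpha(wa)}fT_{\beta a}=\sum_{g:\,ga=wa}c(\alpha,g,\beta)1=c(\alpha,w,\beta)1.
\]
Hence $A_{\mathbb K}(\Gg)$ is simple. The other assertions follow from (F3) and Lemma~\ref{lem:hum}.

(2) Let $m_i$ be the average of $W_s$ over the two generators of $\Gamma_i$ and their inverses. The operators $\Lambda_p(W_g)$ permute the arrows of $\Gg$. The stabiliser of an arrow $\gamma$ is trivial if $\rg(\gamma)=\varnothing$, and equals the stabiliser of $a$ if $\rg(\gamma)$ begins with $a$.

Let $q_i$ be the characteristic function of the set of words whose first letter is fixed by $\Gamma_i$. Then $\Lambda_p(m_i)$ is the identity on the arrows $\gamma$ with $q_i(\rg(\gamma))=1$. By Lemma~\ref{lem:trees}(1), on the remaining arrows it is a direct sum of copies of the Markov operator of the $4$-regular tree. That operator has norm $1$ on $\ell^1$ and $\ell^\infty$, and norm $\sqrt3/2$ on $\ell^2$ by Kesten's theorem. By the Riesz--Thorin theorem, its norm on $\ell^p$ is bounded away from $1$, uniformly for $p\in P$.

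Hence $m_i^n$ converges in $F^P_{\red}(\Gg)$, and the limit is $q_i$. By Lemma~\ref{lem:trees}(2),
\[
(1-q_1)(1-q_2)(1-q_3)=1_{\{\varnothing\}}.
\]
This is a nonzero element of the proper ideal $J^P_{\sing}(\Gg)$.
\end{proof}

\subsection{Two group bundles}
Let $\Gamma$ be a countable abelian group and let $\XX\subseteq\Sub(\Gamma)$ be nonempty and closed. Choose $H_n\in\XX$ so that the set of cluster points of $(H_n)$ is $\XX$. Let $\Gg$ be the quotient of the constant bundle $(\N\cup\{\infty\})\times\Gamma$ with fibres $\Gamma/H_n$ over $n\in\N$ and $\Gamma$ over $\infty$. This is an ample groupoid with abelian isotropy. We have $\XX(\infty)=\XX$, and each $\XX(n)$ consists of the trivial subgroup.

\begin{example}\label{ex:hyperplanes}
Let $\Gamma=\bigoplus_\N\Z/2$, and let $\XX$ consist of the subgroups of index at most two. These are the kernels of the characters of $\Gamma$, so $\XX$ is closed. Every character $\chi$ occurs in $\lambda_{\Gamma/\ker\chi}$. Thus $\bigoplus_{H\in\XX}\lambda_{\Gamma/H}$ weakly contains $\lambda$, and the singular ideal of $C^*_{\red}(\Gg)$ is zero. The latter also follows from \cite[Theorems H and I]{Hume1}. However, $\XX$ has no finite member. So the criteria in \cite[Corollary B and Theorem G]{Hume2} cannot hold as stated.
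\end{example}

\begin{example}\label{ex:uniform}
Let $V=(\Z/2)^2$ and $\Gamma=\bigoplus_\N V$. Let $\XX$ consist of the subgroups $\bigoplus_iL_i$, where each $L_i\le V$ has order two. Every character of $\Gamma$ is trivial on a member of $\XX$, so \Hum\ holds. We show that nevertheless $\Mz(\Gg)\ne\{0\}$.

Let $b\in\C V$ have coefficient $1$ at the identity and $-1/3$ elsewhere. Its sums over cosets of subgroups of order two are $\pm2/3$. Choose disjoint sets of $2^j$ coordinates, for $j\ge1$, and let $b_j$ be the average of the copies of $b$ in the $j$-th set. Put $a_n=b_1\cdots b_n$. Then $a_n$ has coefficient $1$ at the identity, and $\|a_{n+1}-a_n\|_\infty\le2^{-n}$. The sums of $a_n$ over cosets of members of $\XX$ have modulus at most $(2/3)^n$.

Let $U_g$ be the image of $(\N\cup\{\infty\})\times\{g\}$ in $\Gg$. The functions $\sum_ga_n(g)1_{U_g}$ converge uniformly to a nonzero function supported on the fibre over $\infty$. This function is singular.
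\end{example}

Our results concern twists given by continuous $2$-cocycles; general Fell line bundles are not treated. For nonamenable $N_x$ they also leave the following question open.

\begin{problem}
Let $p\in(1,\infty)\setminus\{2\}$. Does $J^{\{p\}}_{\sing}(\Gg)=\{0\}$ imply \Wit?
\end{problem}

\end{document}
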